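\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\Inf}{\mathrm{I}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\parhead}[1]{\medskip\noindent\textbf{#1}}
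\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Tr}{Tr}

\title{The Price of Spectral Bias Amplification\\ is Quasi-Polylogarithmic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
We ask whether bias amplification by expander walks can reach the Gilbert--Varshamov bound. Ta-Shma's construction, and its extension to operators by Jeronimo, Mittal, Roy, and Wigderson, reduce bias to $\eps$ at cost $\eps^{-2-o(1)}$, while the Gilbert--Varshamov bound asks for $O(\eps^{-2})$.

We show that for spectral arguments the answer is no, even if polylogarithmic losses are allowed. Every operator amplifier whose words are within a constant factor of the shortest possible length, explicit or not, has size at least
\[
    \eps^{-2}\cdot 2^{\Omega((\log\log (1/\eps))^2)}.
\]
The same bound holds for walks on free expanders, as introduced by Hsieh, Mohanty, and Zhang, whenever the analysis uses only the norm and the bias of the sign matrix. We also show that this is the right order of growth, by giving an explicit operator amplifier of size $\eps^{-2}\cdot 2^{(\log\log(1/\eps))^{3+o(1)}}$. It yields $\eps$-balanced codes, and almost-Ramanujan Cayley graphs on every expanding group, with quasi-polylogarithmic overhead.
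\end{abstract}

\thispagestyle{empty}
\setcounter{page}{0}
\newpage

\section{Introduction}

A central open problem in coding theory is to construct binary codes that are as good as random ones. We consider the regime where the relative distance is close to $\frac12$. A binary linear code is \emph{$\eps$-balanced} if each nonzero codeword has relative weight between $\frac{1-\eps}{2}$ and $\frac{1+\eps}{2}$. The Gilbert--Varshamov (GV) bound provides such codes of rate $\Omega(\eps^2)$, and no family has rate above $O(\eps^2\log\frac1\eps)$ \cite{MRRW77,Alo09}. If a family has rate $\eps^2/K$, we call $K$ its \emph{overhead}.

The published explicit constructions with overhead $\eps^{-o(1)}$ all start from a code of modest bias and amplify it along expander walks. Rozenman and Wigderson (see \cite{Bog12}) obtained rate $\Omega(\eps^4)$ in this way. Ta-Shma \cite{TaS17} reached $\eps^{2+o(1)}$ using the wide replacement product of \cite{BT11}. Cohen and Cohen \cite{CC26} lowered the overhead by reusing registers, and singled out the constant factor lost at each step on a Ramanujan graph as the remaining barrier. Hsieh, Mohanty, and Zhang \cite{HMZ26} gave a simpler construction that walks on a sequence of free expanders \cite{OW20}. They end by asking whether the loss per step can be removed, so as to move closer to the GV bound. In each of these works the proven overhead is at least $2^{(\log(1/\eps))^{\Omega(1)}}$.

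In this work, we determine how far such arguments can go. We begin with the formulation of Jeronimo, Mittal, Roy, and Wigderson \cite{JMRW25}, who showed that Ta-Shma's construction also amplifies matrix-valued functions. A \emph{contraction} is a linear map of operator norm at most $1$.

\begin{definition}[Operator amplifier]
    A multiset of words $W\subseteq\Sigma^\ell$ is a \emph{$(\lambda,\eps)$-amplifier} if for every map $f$ from $\Sigma$ to the contractions on a finite-dimensional Hilbert space,
    \[
        \Big\lVert \E_{c\sim\Sigma} f(c)\Big\rVert\le\lambda
        \quad\Longrightarrow\quad
        \Big\lVert \E_{w\sim W} f(w_1)f(w_2)\cdots f(w_\ell)\Big\rVert\le\eps .
    \]
\end{definition}

The constant function $f=\lambda$ shows that $\ell\ge\log(1/\eps)/\log(1/\lambda)$. If only $\{\pm1\}$-valued $f$ are considered, then $O(|\Sigma|/\eps^2)$ random words of about this length suffice, by a union bound. Our main result is that for operators there is no such set, however it is found.

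\begin{theorem}\label{thm:lower}
    For every $C\ge1$ there is $c>0$ such that the following holds for all small enough $\eps$. Let $2^{-(\log(1/\eps))^{0.9}}\le\lambda\le\frac12$ and $|\Sigma|\ge4/\lambda^2$. Then every $(\lambda,\eps)$-amplifier $W\subseteq\Sigma^\ell$ with $\ell\le C\log(1/\eps)/\log(1/\lambda)$ satisfies
    \[
        |W|\ \ge\ \eps^{-2}\cdot 2^{c(\log\log(1/\eps))^2}.
    \]
\end{theorem}

Free expander walks are not operator amplifiers, as \cite{HMZ26} point out, but they meet the same barrier. Let $(P_c)_{c\in\Sigma}$ be permutations of $[n_0]$, viewed as the edge labels of a graph. A \emph{schedule} is a multiset $W\subseteq\Sigma^\ell$. It lifts a codeword $x\in\{\pm1\}^{n_0}$ to one of length $n_0|W|$, by multiplying the entries of $x$ along the walk from each vertex with each label sequence in $W$. The lifted code has rate at most $1/|W|$, and the bias of the lift of $x$ is
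\begin{equation}\label{eq:bias}
    \Big|\E_{w\sim W}\big\langle\one,\,DP_{w_\ell}D\cdots DP_{w_1}D\,\one\big\rangle\Big|,
\end{equation}
where $D=\mathrm{diag}(x)$ and the inner product is normalized. The analysis of \cite{HMZ26} uses strong properties of the graph, but only two properties of $D$: it is a contraction, and $\langle\one,D\one\rangle$ is small. We show that no property of the graph can make up for this. Call a vertex $v$ \emph{tree-like} if the vertices $v$, $P_cv$ and $P_cP_g^{-1}v$, for letters $c\ne g$, are all distinct.

\begin{theorem}\label{thm:walks}
    For every $C\ge1$ there is $c>0$ such that the following holds for all small enough $\eps$. Let $W\subseteq\Sigma^\ell$ be a schedule with $1\le\log|\Sigma|\le(\log\frac1\eps)^{0.9}$ and $\ell\log|\Sigma|\le C\log\frac1\eps$. Suppose there are graphs with arbitrarily many tree-like vertices on which \eqref{eq:bias} is at most $\eps$ for every contraction $D$ with $\langle\one,D\one\rangle=0$. Then $|W|\ge\eps^{-2}\cdot2^{c(\log\log(1/\eps))^2}$.
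\end{theorem}

The schedule of \cite{HMZ26} satisfies both conditions on $\ell$ and $|\Sigma|$. We complement the lower bounds with a construction, which shows that the constant loss per step can be avoided.

\begin{theorem}\label{thm:upper}
    Let $\Lambda=\log\log\frac1\eps$. Given $\Sigma$ and a small enough $\eps$, one can construct in time $\mathrm{poly}(|\Sigma|/\eps)$ a $(\frac12,\eps)$-amplifier $W\subseteq\Sigma^\ell$ with $\ell=O(\log\frac1\eps)$ and
    \[
        |W|\ \le\ |\Sigma|\cdot\eps^{-2}\cdot2^{O(\Lambda^3\log^2\Lambda)}.
    \]
\end{theorem}

So for a fixed alphabet of at least $16$ letters, the smallest $(\frac12,\eps)$-amplifier with words of length $O(\log\frac1\eps)$ has size $\eps^{-2}\cdot2^{\Lambda^{\Theta(1)}}$, and the exponent of $\Lambda$ lies between $2$ and $3+o(1)$.

\begin{corollary}\label{cor:apps}
    Let $K=2^{O(\Lambda^3\log^2\Lambda)}$. There are explicit $\eps$-balanced binary linear codes of rate $\eps^2/K$. Moreover, if a Cayley graph $\mathrm{Cay}(G,S)$ has all nontrivial normalized eigenvalues at most $\frac12$ in absolute value, then one can efficiently find a multiset $S'$ of $K|S|/\eps^2$ words in $S$ for which they are at most $\eps$.
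\end{corollary}

\begin{remark}[Scope]
    We do not construct codes that meet the GV bound. Theorem~\ref{thm:walks} limits a method of proof: the matrix $D$ that we produce is not diagonal, and the actual bias of a walk code may be smaller. Both lower bounds also assume that the words are not much longer than necessary. Theorem~\ref{thm:entropy} gives the precise dependence on this assumption.
\end{remark}

\subsection{Overview}

Think of the operators as an adversary with a Hilbert space for memory, who sees a random word $\bw\sim W$ one letter at a time. The adversary is forced to do something with each letter, since the average operator must be small. It may \emph{write} the letter to memory, or \emph{erase} it from memory if it was stored there in advance.

\parhead{Correlation is costly.}
By writing a prefix, applying a contraction, and erasing the suffix, the adversary achieves a value whose square is at least $2^{-\Ent+\Inf}$. Here $\Ent\le\log|W|$ is the entropy of $\bw$, and $\Inf$ is the mutual information between the prefix and the suffix. Thus a set with overhead $K$ can carry at most $\log K$ bits across any cut.

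\parhead{Correlation is needed at every scale.}
There is a third move. The adversary stores a superposition of guesses for the future, erases letters as long as they agree with the guess, and starts writing at the first disagreement. Different times of disagreement lead to orthogonal states, and this gains a polynomial factor. It is the mechanism behind the polynomial factor in Haagerup's inequality \cite{Haa78,Buc99,KS07}.

Our key step, Lemma~\ref{lem:window}, shows that a gain of this size is available for essentially every distribution on a window of $t$ letters. At each cut, we split a matrix of probabilities according to its singular values. The small ones are handled by writing and erasing, and the large ones by guessing. The two parts have entries of both signs, but their sum is nonnegative. Nonnegativity lets us play on all windows at once, whatever the dependence between them.

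A polynomial gain in every window would be ruinous. To offset it, $W$ must carry $\Omega(\log t)$ more bits across a cut at scale $4t$ than at scale $t$. Summing over scales gives $\log K=\Omega(\log^2\ell)$. The lower bound of Hoza, Pyne, and Vadhan \cite{HPV21} for fooling permutation branching programs also accumulates over scales, though we do not use their argument.

\parhead{Steps without loss.}
The construction supplies correlation at each scale. It doubles the length of a walk recursively, in the manner of \cite{INW94}, with one new register per level. Registers that are reused at geometric time scales also appear in \cite{CC26}. Our register accumulates a quadratic checksum of the random coins. At a nonzero frequency of the register, almost every step becomes a Fourier transform over $\F_q$, whose norm is exactly $q^{-1/2}$. Only the zero frequency needs the inductive hypothesis. Between the two halves, we run a short wide replacement walk \cite{BT11,TaS17} driven by the checksum. It is an expander under every signing by a character, much like the all-signings property of \cite{HMZ26}, and this prevents both halves from being at their worst together.

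\subsection{Organization}

Section~\ref{sec:lower} proves Theorems~\ref{thm:lower} and~\ref{thm:walks}. Section~\ref{sec:upper} gives the construction and proves Theorem~\ref{thm:upper} and Corollary~\ref{cor:apps}. The two sections are independent.

\section{The Lower Bound}\label{sec:lower}

\subsection{Ingredients and Notation}

Logarithms are to base $2$. We write $\Ent$ for Shannon entropy, $\Inf$ for mutual information, $\norm{\cdot}$ for the operator norm and $\norm{\cdot}_F$ for the Frobenius norm. For a distribution $Q$ on words, we use the same letter for its marginals and conditionals. Conditioning on a null event gives $0$.

\begin{fact}[Schur test]\label{fact:schur}
    Suppose $A(i,j)^2\le p(i,j)\,p'(i,j)$ with $p,p'\ge0$. If $\sum_ip(i,j)\le\alpha$ for all $j$ and $\sum_jp'(i,j)\le\alpha'$ for all $i$, then $\norm A\le\sqrt{\alpha\alpha'}$.
\end{fact}
\begin{proof}
    By Cauchy--Schwarz, $\sum|A(i,j)a_ib_j|\le(\sum p(i,j)b_j^2)^{1/2}(\sum p'(i,j)a_i^2)^{1/2}$.
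\end{proof}

\parhead{Tests.}
Let $|\Sigma|=m\ge2$. Let $\calI$ be the real Hilbert space with orthonormal basis $e_\circ$ and $(e_g)_{g\in\Sigma}$. Let $\calO$ have orthonormal basis $e_\circ$, $(e_c)_{c\in\Sigma}$ and $(e_{(c,g)})_{c\ne g}$. For each letter $c$, define an isometry $u_c\colon\calI\to\calO$ by
\[
    u_ce_\circ=e_c,\qquad u_ce_c=e_\circ,\qquad u_ce_g=e_{(c,g)}\quad(g\ne c).
\]
This is a finite piece of the regular representation of the free group.

\begin{definition}[Test]
    A \emph{test} is a function $\phi\colon\Sigma^\ell\to\R$ of the form
    \[
        \phi(w)=B_\ell\,(u_{w_\ell}\otimes I)\,B_{\ell-1}\cdots B_1\,(u_{w_1}\otimes I)\,B_0,
    \]
    where $\calL_1,\dots,\calL_\ell$ are finite-dimensional Hilbert spaces, and the maps $B_0\colon\R\to\calI\otimes\calL_1$, $B_s\colon\calO\otimes\calL_s\to\calI\otimes\calL_{s+1}$ and $B_\ell\colon\calO\otimes\calL_\ell\to\R$ are contractions. The \emph{value} of a random word $\bw$ is $\val(\bw)=\sup_\phi\E\phi(\bw)$.
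\end{definition}

We describe tests by what they do to their memory on the letter $c$. To \emph{write}, a test presents its memory $y$ as $e_\circ\otimes y$ and obtains $e_c\otimes y$. To \emph{compare}, it presents a stored letter $g$ as $e_g\otimes y$. It obtains $e_\circ\otimes y$ if $g=c$, and $e_{(c,g)}\otimes y$ otherwise. To \emph{erase}, it compares and then projects onto the first outcome. Since $\calL_s$ may be a direct sum, orthogonal parts of the memory may perform different operations.

\begin{observation}\label{obs:tests}
    The following are tests:
    \begin{enumerate}
        \item a convex combination of tests;
        \item the function $(w,w')\mapsto\phi(w)\phi'(w')$ on concatenated words, for tests $\phi$ and $\phi'$;
        \item the restriction of a test obtained by fixing some initial and final letters;
        \item the function $w\mapsto A(w_{\le s},w_{>s})$, for any matrix $A$ with $\norm A\le1$.
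    \end{enumerate}
\end{observation}
\begin{proof}
    For the first, take a direct sum, and put the square roots of the weights in $B_0$ and $B_\ell$. For the second, compose. For the third, absorb the fixed operators into $B_0$ and $B_\ell$. For the fourth, write $s$ letters, apply $A^\top$, and erase the other letters.
\end{proof}

Everything follows from a statement about entropy.

\begin{theorem}\label{thm:entropy}
    For every $\rho\in(0,1]$ there is $\ell_0$ with the following property. If $\ell\ge\ell_0$ and $\bw$ is a random word in $\Sigma^\ell$ with $\Ent(\bw)\ge\rho\,\ell\log m$, then
    \[
        2\log\val(\bw)\ \ge\ -\Ent(\bw)+\tfrac{\rho}{1000}\log^2\ell .
    \]
\end{theorem}

\subsection{Analyzing a Random Word}

We start with the bound from a single cut. By Jensen's inequality, $\log\val(\bw)\ge\E\log\phi(\bw)$ for each test $\phi$ that is positive on the support of $\bw$.

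\begin{lemma}\label{lem:cut}
    For every random word $\bw$ and every $s$, we have $2\log\val(\bw)\ge-\Ent(\bw)+\Inf(\bw_{\le s};\bw_{>s})$.
\end{lemma}
\begin{proof}
    Let $Q$ be the law of $\bw$, and put $\phi(w)=\sqrt{Q(w_{\le s}\mid w_{>s})\,Q(w_{>s}\mid w_{\le s})}$. This is a test by Fact~\ref{fact:schur} and Observation~\ref{obs:tests}. We have $2\E\log\phi(\bw)=-\Ent(\bw_{\le s}\mid\bw_{>s})-\Ent(\bw_{>s}\mid\bw_{\le s})$, which equals the right-hand side.
\end{proof}

Now let $Q$ be a distribution on $\Sigma^{4t}$, and split a word into quarters $w=(w^1,w^2,w^3,w^4)$. Define
\[
    M_L(w)=\sqrt{Q(w^1\mid w^2)\,Q(w^2,w^3,w^4\mid w^1)},\qquad
    M_R(w)=\sqrt{Q(w^4\mid w^3)\,Q(w^1,w^2,w^3\mid w^4)}.
\]
By Fact~\ref{fact:schur}, $M_L$ is a contraction when cut after the first quarter, and $M_R$ is a contraction when cut before the last. So both are tests.

Divide the second quarter into $n$ consecutive \emph{blocks}, and fix a threshold $\nu\ge3\log n$. A block is \emph{active in $w$} if the string that $w$ has there has marginal probability at most $2^{-\nu}$. Call $w$ \emph{tame} if $Q(w^1\mid w^2)\le2^{\nu/2}Q(w^1)$. Let $\xi(w)$ be the fraction of blocks active in $w$ if $w$ is tame, and $0$ otherwise. Our main lemma improves on $M_L$ and $M_R$ pointwise.

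\begin{lemma}\label{lem:window}
    There is a test $\phi$ such that $\phi(w)\ge\frac13\,n^{1/4}\,\xi(w)\min\{M_L(w),M_R(w)\}$ for all $w\in\Sigma^{4t}$.
\end{lemma}

\begin{corollary}\label{cor:window}
    There is a test $\phi^*\ge0$ such that, on the support of $Q$,
    \[
        2\log\phi^*\ \ge\ \log M_L+\log M_R+\tfrac14\,\xi\log n-5 .
    \]
\end{corollary}
\begin{proof}
    Take $\phi^*=\frac13(M_L+M_R+\phi)$. Then $3\phi^*\ge\max\{M_L,M_R\}$. Also, since $1+n^{1/4}\xi\ge n^{\xi/4}$ for $\xi\in[0,1]$, we have $3\phi^*\ge\frac13n^{\xi/4}\min\{M_L,M_R\}$. Multiply the two bounds and use $27<2^5$.
\end{proof}

We defer the proof of Lemma~\ref{lem:window} and first derive the theorems.

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
    Write $\Ent=\Ent(\bw)$ and $\kappa=2\log\val(\bw)+\Ent$. We may assume $\kappa\le\log^2\ell$. By Lemma~\ref{lem:cut}, the mutual information across every cut is at most $\kappa$. In particular, $\kappa\ge0$.

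    \parhead{Padding.}
    Let $r=\lceil\log\ell\rceil$, $N=2^{r+1}\le4\ell$, $j_0=\lceil r/2\rceil$, $\beta=2^{j_0}$ and $\nu=\ell^{1/4}$. Fix a shift $\sigma\in\{0,\beta,\dots,2^r-\beta\}$. Pad $\bw$ to length $N$ with a fixed letter, putting $\sigma$ copies in front and the rest at the end. This keeps the entropy, keeps the bound $\kappa$ at every cut, and does not increase the value.

    Let $S_j$ be the sum of the entropies of the $N/2^j$ dyadic intervals of length $2^j$ in the padded word. By the chain rule, $S_j-\Ent$ is the sum over these intervals of the mutual information between the interval and everything before it. Hence
    \begin{equation}\label{eq:ej}
        S_j=\Ent+\frac N{2^j}\,E_j\qquad\text{for some }E_j\in[0,\kappa].
    \end{equation}

    \parhead{One scale.}
    Fix $j$ with $j_0\le j\le r-2$, and let $t=2^j$. Cut the padded word into $N/4t$ windows of length $4t$. Apply Corollary~\ref{cor:window} to the marginal of each window, with $n=2^{j-j_0}$ blocks of length $\beta$. This is allowed because $\nu\ge3\log n$ for large $\ell$. In each window,
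    \[
        -2\E\log(M_LM_R)=2\Ent(\bw^1\bw^2\bw^3\bw^4)+\Ent(\bw^1\bw^2)+\Ent(\bw^3\bw^4)-\sum_{i=1}^4\Ent(\bw^i).
    \]
    By \eqref{eq:ej}, the sum of $\E\log(M_LM_R)$ over all windows is therefore
    \[
        -\tfrac12\big(2S_{j+2}+S_{j+1}-S_j\big)=-\Ent-\frac N{4t}\big(E_{j+2}+E_{j+1}-2E_j\big).
    \]
    The product of the tests $\phi^*$ over all windows is a test that is positive on the support. Let $\bar\xi_j$ be the average over windows of $\E\xi$. Jensen's inequality for the product gives, after rearranging,
    \begin{equation}\label{eq:scale}
        E_{j+2}+E_{j+1}-2E_j+\frac{4t}N\,\kappa\ \ge\ \tfrac14\,\bar\xi_j\,(j-j_0)-5 .
    \end{equation}

    \parhead{All scales.}
    Sum \eqref{eq:scale} over $j_0\le j\le r-2$. The terms $E_j$ telescope to at most $E_r+2E_{r-1}\le3\kappa$, and the factors $4t/N$ sum to at most $1$. So for every shift $\sigma$,
    \begin{equation}\label{eq:sum}
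        4\kappa\ \ge\ \frac14\sum_{j=j_0}^{r-2}\bar\xi_j\,(j-j_0)-5r .
    \end{equation}

    It remains to bound $\bar\xi_j$ from below, on average over $\sigma$. Let $a$ be the expected number of active blocks among all $N/\beta$ dyadic intervals of length $\beta$. It does not depend on $\sigma$. A block has fewer than $2^\nu$ inactive values, so its entropy is at most $1+\nu+\Pr[\text{active}]\cdot\beta\log m$. Summing over blocks and using $\Ent\ge\rho\ell\log m$,
    \[
        \frac{\beta a}N\ \ge\ \frac{\rho\ell}N-\frac{1+\nu}\beta\ \ge\ \frac\rho4-o(1).
    \]
    For a uniformly random shift, each block that meets $\bw$ lies in the second quarter of its window with probability exactly $\frac14$. The second quarters contain $N/4\beta$ blocks in all. So the average fraction of active blocks in a second quarter is $\beta a/N$.

    Finally, in a given window, let $\iota=\log\big(Q(\bw^1\mid\bw^2)/Q(\bw^1)\big)$. Then $\E\iota=\Inf(\bw^1;\bw^2)\le\kappa$, and $\Pr[\iota<-s]\le2^{-s}$ for all $s\ge0$. Hence $\E\max\{\iota,0\}\le\kappa+2$. By Markov's inequality, the window fails to be tame with probability at most $2(\kappa+2)/\nu=o(1)$.

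    Thus $\E_\sigma\bar\xi_j\ge\rho/5$ for large $\ell$. Averaging \eqref{eq:sum} over $\sigma$ gives $\kappa\ge\rho r^2/640-O(r)$, as required.
\end{proof}

\begin{corollary}\label{cor:size}
    For every $C\ge1$ there is $c>0$ such that the following holds for small enough $\eps$. Let $L=\log\frac1\eps$, and let $\bw$ be a random word in $\Sigma^\ell$ with $\log m\le5L^{0.9}$ and $\ell\log m\le5CL$. If $\val(\bw)\le\eps$, then $\Ent(\bw)\ge2L+c\log^2L$.
\end{corollary}
\begin{proof}
    Lemma~\ref{lem:cut} gives $\Ent(\bw)\ge2L$. It follows that $\Ent(\bw)\ge\frac2{5C}\,\ell\log m$, and that $\ell\ge2L/\log m\ge\frac25L^{0.1}$. Now apply Theorem~\ref{thm:entropy}.
\end{proof}

The two lower bounds follow by realizing each test in the relevant model.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
    Let $m=\lceil4/\lambda^2\rceil$, so that $m\le|\Sigma|$ and $\log m\le5\log\frac1\lambda$. Choose a map $\chi\colon\Sigma\to[m]$ under which each $c\in[m]$ has probability $p_c\le2/m$. Let $\bw\in[m]^\ell$ be the letterwise image of a random word of $W$. We consider tests over the alphabet $[m]$.

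    For a unit vector $y=y_\circ e_\circ+\sum_gy_ge_g$, we have
    \[
        \sum_cp_cu_cy=y_\circ\sum_cp_ce_c+\Big(\sum_gp_gy_g\Big)e_\circ+\sum_{c\ne g}p_cy_ge_{(c,g)}.
    \]
    The squared norm of this vector is at most $2\sum_cp_c^2\le4/m\le\lambda^2$.

    Given a test $\phi$, write it as $U_\ell(w_\ell)\cdots U_1(w_1)$. Here $U_s(c)=B_s(u_c\otimes I)$ for $s>1$, and $U_1(c)=B_1(u_c\otimes I)B_0$. Each $U_s(c)$ is a contraction from a space $\calH_{s-1}$ to a space $\calH_s$, where $\calH_0=\calH_\ell=\R$. Let $U(c)$ be the operator on $\calH_0\oplus\dots\oplus\calH_\ell$ that acts as $U_s(c)$ on $\calH_{s-1}$ and as zero on $\calH_\ell$. Put $f(c)=U(\chi(c))^\top$. Then $f$ takes contractions as values, and $\norm{\E f}\le\lambda$. Moreover, $\E\phi(\bw)$ is an entry of the matrix $\E_{w\sim W}f(w_1)\cdots f(w_\ell)$. Hence $\val(\bw)\le\eps$. Corollary~\ref{cor:size} and the bound $\Ent(\bw)\le\log|W|$ finish the proof.
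\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walks}]
    Let $\phi$ be a test. For a tree-like vertex $v$, let $\delta_v$ denote its indicator vector, scaled to have unit norm. Embed $\calI$ and $\calO$ in $\R^{n_0}$ by
    \[
        \calI:\ e_\circ\mapsto\delta_v,\quad e_g\mapsto P_g^{-1}\delta_v;\qquad\quad
        \calO:\ e_\circ\mapsto\delta_v,\quad e_c\mapsto P_c\delta_v,\quad e_{(c,g)}\mapsto P_cP_g^{-1}\delta_v .
    \]
    Both embeddings are isometric, and under them $P_c$ acts as $u_c$. In a graph with enough tree-like vertices, we can greedily choose as many as we like whose embeddings have disjoint supports. Use two of them for each basis vector of each $\calL_s$, and take the difference of their embeddings divided by $\sqrt2$. This gives isometries $\iota_s$ on $\calI\otimes\calL_s$ and $o_s$ on $\calO\otimes\calL_s$ with $P_c\iota_s=o_s(u_c\otimes I)$. Their ranges are orthogonal to $\one$, and ranges with different $s$ are orthogonal to each other.

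    Let $o_0=\iota_{\ell+1}$ be the map $\R\to\R^{n_0}$ that sends $1$ to $\one$, and put $D=\sum_{s=0}^\ell\iota_{s+1}B_so_s^*$. The summands have orthogonal domains and orthogonal ranges, so $D$ is a contraction. Also $\langle\one,D\one\rangle=0$, and
    \[
        \langle\one,DP_{w_\ell}D\cdots DP_{w_1}D\one\rangle=\phi(w)\qquad\text{for every }w.
    \]
    So a random word of $W$ has value at most $\eps$, and Corollary~\ref{cor:size} applies.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:window}}

Put $\theta=n^{-1/4}$. Let $M(w)=\min\{M_L(w),M_R(w)\}$ if $w$ is tame, and $M(w)=0$ otherwise. Since $M_L(w)^2=Q(w)\,Q(w^1\mid w^2)/Q(w^1)$, we have
\begin{equation}\label{eq:tame}
    M(w)^2\le2^{\nu/2}Q(w)\qquad\text{for all }w.
\end{equation}

For $k\in[n]$, write $w=(x,y)$, where $x$ consists of the letters before the $k$-th block, and $y$ consists of that block and all later letters. Define the matrix
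\[
    A_k(x,y)=M(x,y)\cdot\mathbb{I}[\text{block $k$ is active in }(x,y)].
\]
As functions of $w$, these matrices sum to $n\,\xi(w)\min\{M_L(w),M_R(w)\}$. Our aim is to bound this sum from above by $3n^{3/4}$ times a test.

Let $h_k$ be the orthogonal projection onto the span of the right singular vectors of $A_k$ with singular value greater than $\theta$. Then
\begin{equation}\label{eq:hk}
    \norm{A_k(I-h_k)}\le\theta\qquad\text{and}\qquad 0\preceq h_k\preceq\theta^{-2}A_k^\top A_k .
\end{equation}
Write $h_k=h_k^{=}+h_k^{\ne}$, where $h_k^=$ keeps the entries $(y',y)$ for which $y'$ and $y$ agree on the whole $k$-th block. Lemma~\ref{lem:window} follows from the next two lemmas.

\begin{lemma}\label{lem:small}
    For each $k$, the function $A_k(I-h_k^{\ne})$ equals $2\theta$ times a test.
\end{lemma}

\begin{lemma}\label{lem:large}
    There is a test $\psi$ such that $\sum_kA_kh_k^{\ne}\le\frac{\sqrt n}\theta\,\psi$, as functions on $\Sigma^{4t}$.
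\end{lemma}

Indeed, they show that $\sum_kA_k$ is at most $2n\theta+\sqrt n/\theta=3n^{3/4}$ times a convex combination of tests.

\subsubsection*{Proof of Lemma~\ref{lem:small}: Small singular values}

\begin{proof}
    The matrix $h_k^=$ is block diagonal, with one diagonal block for each value $b$ of the $k$-th block of the word. Let $A_{k,b}$ consist of the columns of $A_k$ that begin with $b$. It is zero if $b$ is inactive. Otherwise \eqref{eq:tame} gives $\norm{A_{k,b}}_F^2\le2^{\nu/2}2^{-\nu}$. By \eqref{eq:hk}, we get $\norm{h_k^=}\le\theta^{-2}2^{-\nu/2}$. Also $\norm{A_k}\le\norm{A_k}_F\le2^{\nu/4}$. Since $\nu\ge3\log n$,
    \[
        \norm{A_kh_k^=}\le\theta^{-2}2^{-\nu/4}\le\theta .
    \]
    Hence $A_k(I-h_k^{\ne})=A_k(I-h_k)+A_kh_k^=$ has norm at most $2\theta$, and Observation~\ref{obs:tests} applies.
\end{proof}

\subsubsection*{Proof of Lemma~\ref{lem:large}: Large singular values}

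\begin{proof}
    Let $p$ be a position in the $k$-th block. For strings $g,z\in\Sigma^{4t-p+1}$ with different first letters, define
    \[
        Z_p(g,z)=\Big(\sum_vh_k(vg,vz)^2\Big)^{1/2},
    \]
    where $v$ ranges over all strings on the positions of the $k$-th block that precede $p$. In the product $(A_kh_k^{\ne})(x,y)=\sum_{y'}A_k(x,y')h_k^{\ne}(y',y)$, group the strings $y'$ by the first position $p$ at which they differ from $y$. Since $0\le A_k\le M$, this gives
    \begin{equation}\label{eq:Psi}
        \sum_k(A_kh_k^{\ne})(w)\ \le\ \Psi(w):=\sum_{p=t+1}^{2t}\ \sum_{g\,:\,g_1\ne w_p}M(w_{<p},g)\,Z_p(g,w_{\ge p}).
    \end{equation}

    Collect the numbers $Z_p(g,w_{\ge p})$ in one matrix $Z$, with rows indexed by the triples $(p,g,w_p\cdots w_{3t})$ and columns indexed by $w^4$. We claim that $\norm Z\le\sqrt n/\theta$. Since $h_k$ is a projection, \eqref{eq:hk} and the bound $M\le M_R$ give, for each $y=(y^-,w^4)$,
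    \[
        \sum_{y'}h_k(y',y)^2=h_k(y,y)\le\theta^{-2}\sum_xM_R(x,y)^2=\theta^{-2}\,Q(w^4\mid w^3)\,Q(y^-\mid w^4).
    \]
    In particular, an entry of $Z$ vanishes when $Q(w^4\mid w^3)=0$. Factor the square of each other entry as $Q(w^4\mid w^3)$ times a remainder. The row index determines $w^3$, so the first factors sum to at most $1$ along each row. Each entry of each $h_k$ is used at most once in $Z$. By the display, the remainders sum along each column to at most $\sum_k\sum_{y^-}\theta^{-2}Q(y^-\mid w^4)\le n/\theta^2$. The claim follows from Fact~\ref{fact:schur}.

    We now describe the test $\psi$.
    \begin{enumerate}
        \item Write $w^1$. Then apply the map $e_{w^1}\mapsto\sum_{g\in\Sigma^{3t}}M(w^1,g)\,e_g$. It is a contraction by Fact~\ref{fact:schur}, because $0\le M\le M_L$. We call $g$ the guess.
        \item During $w^2$, compare each letter with the first remaining letter of the guess. If they agree, continue comparing. If they disagree at position $p$, move to a part of the memory labeled $p$. That part keeps both letters and the rest of the guess, and writes all further letters.
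        \item After $w^2$, discard the part of the memory that is still comparing, and write $w^3$. The memory is now
        \[
            \sum_{p=t+1}^{2t}\ \sum_{g\,:\,g_1\ne w_p}M(w_{<p},g)\;e_{(p,\,g,\,w_p\cdots w_{3t})}.
        \]
        \item Apply the contraction $\frac\theta{\sqrt n}Z^\top$, and erase $w^4$.
    \end{enumerate}
    All other maps between letters only relabel or discard basis vectors. So $\psi$ is a test, and $\psi=\frac\theta{\sqrt n}\Psi$. The lemma follows from \eqref{eq:Psi}.
\end{proof}

\section{Almost-Optimal Amplifiers}\label{sec:upper}

\subsection{Ingredients and Notation}

Let $q$ be a power of two, and let $\omega(a)=(-1)^{\Tr a}$ be the standard additive character of $\F_q$. Fix a map $f$ from $\Sigma$ to the contractions on $\calH$ with $\norm{\E f}\le\frac12$. Nothing that we construct depends on $f$. We use two published results.

\begin{fact}[Weil bound, {\cite[Theorem 5.38]{LN97}}]\label{fact:weil}
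    If $p\in\F_q[X]$ has odd degree $d$, then $|\E_{a\sim\F_q}\omega(p(a))|\le(d-1)/\sqrt q$.
\end{fact}

\begin{fact}[Special case of \cite{Alo21}]\label{fact:expanders}
    For every large enough $n$, one can construct in time $\mathrm{poly}(n)$ a $2^{16}$-regular graph on $n$ vertices whose nontrivial normalized eigenvalues are at most $0.01$ in absolute value.
\end{fact}

By repeating each letter a constant number of times, we may assume that there is such a graph on $\Sigma$. Using perfect matchings in its bipartite double cover, we write its normalized adjacency matrix as an average $A=\E_cP_c$ of $2^{16}$ permutations.

\begin{definition}[Walk]
    A \emph{walk} on a finite set $V$ is a list of instructions that act on a state $v\in V$. There are three kinds.
    \begin{itemize}
        \item A \emph{move} applies a permutation of $V$.
        \item A \emph{read} outputs a letter of $\Sigma$ determined by $v$.
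        \item A \emph{step} is given by a permutation $\pi$ of $V\times\F_q$. It draws a uniform coin $a\in\F_q$, computes $(v',a')=\pi(v,a)$, goes to $v'$, and \emph{drops} $a'$. The step is \emph{idle} if $\pi$ is the identity.
    \end{itemize}
    A walk $X$ acts on functions $F\colon V\to\calH$ by $(T_XF)(v)=\E[f(w_1)\cdots f(w_\ell)F(v_{\mathrm{end}})]$, where $w$ is the output and $v_{\mathrm{end}}$ is the final state when $X$ starts at $v$. If $X$ has $\tau$ steps, its \emph{gain} is $q^{\tau/2}\norm{T_X}$.
\end{definition}

The operator $T_X$ is the product of the operators of the instructions, and each of them is a contraction on $L^2(V;\calH)$. Adding an unused coordinate to the state does not change the gain. Let $W_X$ be the multiset of outputs over all starting states and all coins. Applying $T_X$ to constant functions shows that
\begin{equation}\label{eq:output}
    |W_X|=|V|\,q^\tau\qquad\text{and}\qquad\Big\lVert\E_{w\sim W_X}f(w_1)\cdots f(w_\ell)\Big\rVert\le\norm{T_X}.
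\end{equation}
So we need a long walk with few states and small gain.

\parhead{Checksum registers.}
Suppose $V=V'\times R$ with $R=\F_q^B$. We call $R$ a \emph{checksum register} of $X$ if every move and step changes $r\in R$ only by adding a quantity independent of $r$, and nothing else (the other coordinates, the dropped coins, the letters read) depends on $r$. Then, for each \emph{frequency} $\alpha\in\F_q^B$, every instruction preserves the functions of the form $\omega(\langle\alpha,r\rangle)F(v')$. Let $T_{X,\alpha}$ be the restriction of $T_X$ to these functions, and put
\[
    \mu(X)=q^\tau\,\E_\alpha\norm{T_{X,\alpha}}^2 .
\]
Every walk has the trivial checksum register, with $B=0$. In that case $\mu(X)$ is the square of the gain.

\subsection{The Construction}

We use two operations. The first adds to the checksum register.

\begin{definition}[Twist]
    Let $X$ be a walk on $V$ with $\tau<q$ steps, and let $d\ge0$. Append an idle step to $X$, and let $\pi_1,\dots,\pi_{\tau+1}$ be the resulting steps. Choose distinct $z_1,\dots,z_{\tau+1}\in\F_q$. The \emph{$d$-twist} of $X$ is a walk on $V\times\F_q\times\F_q^{d+1}$. Its moves and reads are those of $X$. Its $s$-th step, on coin $a$, is
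    \[
        (v,\ y,\ r')\ \longmapsto\ \big(\pi_s(v,a),\ \ r'+ay\cdot(1,z_s,\dots,z_s^d)\big),\qquad\text{dropping }y .
    \]
\end{definition}

Here the pair $\pi_s(v,a)$ fills the first two coordinates, so the coin that $X$ would drop is kept for one more step. The rule is invertible, so it is a step. If $R$ is a checksum register of $X$, then $R\times\F_q^{d+1}$ is a checksum register of the twist.

\begin{lemma}\label{lem:twist}
    If $X'$ is the $d$-twist of $X$, then $\mu(X')\le q^{d+1}+q^{-d}\mu(X)$.
\end{lemma}

The second operation uses up the checksum register. It is a walk with no steps, which takes its choices from the register.

\begin{lemma}[Junction]\label{lem:junction}
    For every $B\ge1$ there are walks $(\Pi_r)_{r\in\F_q^B}$ on $\Sigma\times\F_q^{32B}$, all with the same pattern of moves and reads, with no steps and $B\log q$ reads, such that for every $\alpha\in\F_q^B$,
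    \[
        \Big\lVert\E_r\omega(\langle\alpha,r\rangle)\,T_{\Pi_r}\Big\rVert\le\gamma(B)\,q^{-B/2},\qquad\text{where }\gamma(B)=(B+1)^2(64B)^B\sqrt q .
    \]
\end{lemma}

Given a walk $Y$ with a $\Sigma$-coordinate and a checksum register $\F_q^B$, we add a new coordinate in $\F_q^{32B}$ to the state. We let $\Pi$ be the walk that runs $\Pi_r$ when the register holds $r$. The \emph{double} of $Y$ runs $Y$, then $\Pi$, and then $Y$ again.

\parhead{The amplifier and its parameters.}
Recall that $\Lambda=\log\log\frac1\eps$, which we assume is large. Set
\[
    \log q=\lceil\Lambda\log\Lambda\rceil,\qquad k=\lceil3\log\Lambda\rceil,\qquad G^*=2e^6k(\Lambda+1),\qquad\tau=\big\lceil2\log_q\tfrac1\eps+2G^*\big\rceil .
\]
Note that $\tau\le q$. By taking binary digits of $\tau+2k$, we find integers $\tau_0,\dots,\tau_J$ with
\[
    0\le\tau_0<2k,\qquad\tau_j-2(\tau_{j-1}+k)\in\{0,1\},\qquad\tau_J=\tau .
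\]
Then $2^{J+1}k\le\tau+2k$, so $J\le\Lambda$. Define numbers $G_0=k$ and
\[
    D_j=\lceil2G_{j-1}\rceil,\qquad B_j=D_j+k,\qquad G_j=\Big(\frac12+\frac3\Lambda\Big)B_j+4 .
\]
We have $G_j\le(1+6/\Lambda)G_{j-1}+2k$. Hence, for $j\le J$,
\begin{equation}\label{eq:G}
    G_j\le2e^6k(j+1)\le G^*\qquad\text{and}\qquad B_j\le\Lambda^2\le2^k-1 .
\end{equation}

The walk $X_0$ on $\Sigma$ consists of $\tau_0$ idle steps. To define $X_j$, choose nonnegative integers with
\begin{equation}\label{eq:tiers}
    d_1+\dots+d_k=D_j\qquad\text{and}\qquad d_i\le1+d_{i+1}+\dots+d_k\quad\text{for all }i .
\end{equation}
Since $D_j\le2^k-1$, these can be chosen greedily, starting from $d_k$. Regard $X_{j-1}$ as having the trivial checksum register, and apply the $d_1$-twist, then the $d_2$-twist, and so on. The result $Y_j$ has $\tau_{j-1}+k$ steps and checksum register $\F_q^{B_j}$. Let $X_j$ be the double of $Y_j$, followed by an idle step if one is needed to reach $\tau_j$ steps. Our amplifier is $W=W_{X_J}$.

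\subsection{Analyzing the Construction}

Running a walk twice may square its gain. The junction replaces the square of the worst case by an average over frequencies.

\begin{lemma}\label{lem:double}
    If $Y$ has checksum register $\F_q^B$, then its double has gain at most $\gamma(B)\,q^{B/2}\mu(Y)$.
\end{lemma}
\begin{proof}
    Decompose $T_YT_\Pi T_Y$ into blocks according to the frequency of the register. The $(\alpha,\beta)$ block of $T_\Pi$ is $\E_r\omega(\langle\alpha+\beta,r\rangle)T_{\Pi_r}$, tensored with the identity on the other coordinates. So by Lemma~\ref{lem:junction}, the $(\alpha,\beta)$ block of the product has norm at most $\gamma(B)q^{-B/2}\norm{T_{Y,\alpha}}\norm{T_{Y,\beta}}$. The norm of a block matrix is at most the norm of the matrix of these bounds, which has rank one. If $Y$ has $\tau'$ steps, we get
    \[
        \norm{T_YT_\Pi T_Y}\le\gamma(B)\,q^{-B/2}\sum_\alpha\norm{T_{Y,\alpha}}^2=\gamma(B)\,q^{B/2}\,q^{-\tau'}\mu(Y).
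    \]
    The double has $2\tau'$ steps, so the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
    We show by induction that $X_j$ has gain at most $q^{G_j}$. For $j=0$, the gain is at most $q^{\tau_0/2}\le q^k$. For $j\ge1$, apply Lemma~\ref{lem:twist} $k$ times and use \eqref{eq:tiers} to get
    \[
        \mu(Y_j)\le\sum_{i=1}^kq^{d_i+1-(d_{i+1}+\dots+d_k)}+q^{-D_j}q^{2G_{j-1}}\le kq^2+1\le q^3 .
    \]
    Since $B_j\le\Lambda^2$, we have $\gamma(B_j)\le\sqrt q\cdot2^{3B_j\log\Lambda}\le q^{1/2+3B_j/\Lambda}$. An idle step multiplies the gain by $\sqrt q$. So Lemma~\ref{lem:double} bounds the gain of $X_j$ by $q^{B_j/2+3B_j/\Lambda+4}=q^{G_j}$.

    It follows that $\norm{T_{X_J}}\le q^{G^*-\tau/2}\le\eps$. By \eqref{eq:output}, $W$ is a $(\frac12,\eps)$-amplifier. Level $j$ multiplies the number of states by $q^{k+33B_j}$, and $B_j=O(jk)$ by \eqref{eq:G}. Hence
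    \[
        |W|\le O(|\Sigma|)\cdot q^{O(J^2k)}\cdot q^\tau=|\Sigma|\cdot\eps^{-2}\cdot2^{O(\Lambda^3\log^2\Lambda)}.
    \]
    The walk $X_J$ contains $2^{J-j}$ junctions of level $j$. So its words have length
    \[
        \sum_{j=1}^J2^{J-j}B_j\log q=O(2^Jk\log q)=O(\log\tfrac1\eps).
    \]
    All words can be listed by running $X_J$ from every state on every sequence of coins.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
    For codes, take an explicit $\frac12$-balanced linear code of constant rate and length $n_0$ \cite{NN93}, and let $\Sigma=[n_0]$. Encode a codeword $x$ by the bits $x_{w_1}\oplus\dots\oplus x_{w_\ell}$ for $w\in W$, and apply the theorem to $f(i)=(-1)^{x_i}$. For Cayley graphs, let $\Sigma=S$, and let $f$ be the regular representation restricted to the functions of mean zero. Take $S'$ to consist of the words of $W$ and their inverses.
\end{proof}

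\subsection{Proofs of Lemmas~\ref{lem:twist} and~\ref{lem:junction}}

\subsubsection*{Proof of Lemma~\ref{lem:twist}: Twisted steps are Fourier transforms}

\begin{proof}
    Let $\beta$ be a frequency of the old register and $\alpha\in\F_q^{d+1}$ a frequency of the new one. Put $p_\alpha(z)=\sum_{i=0}^d\alpha_iz^i$. At frequency $\alpha$, the $s$-th step sends a function $F$ on $V\times\F_q$ to
    \[
        (v,y)\ \longmapsto\ \E_a\ \omega\big(p_\alpha(z_s)\,ay\big)\,F(\pi_s(v,a)).
    \]
    Composing with the permutation $\pi_s$ preserves the norm. If $p_\alpha(z_s)\ne0$, then the average over $a$ is a Fourier transform, which multiplies the norm by exactly $q^{-1/2}$. All other instructions are contractions. So $q^{\tau+1}\norm{T_{X',(\beta,\alpha)}}^2\le q^{z(\alpha)}$, where $z(\alpha)$ is the number of $s$ with $p_\alpha(z_s)=0$.

    If $\alpha\ne0$, then $z(\alpha)\le d$. A uniformly random $p_\alpha$ vanishes on a given set of $z\le d$ points with probability $q^{-z}$. Since $\tau+1\le q$,
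    \[
        \E_\alpha\big[\mathbb{I}[\alpha\ne0]\,q^{z(\alpha)}\big]\le\sum_{z=0}^d\binom{\tau+1}z\le q^{d+1}.
    \]

    Now let $\alpha=0$. The appended step comes last in time, so its operator is applied first. It is a contraction, and its output does not depend on $y$. On such functions, the remaining instructions act exactly as they do in $X$. Hence $\norm{T_{X',(\beta,0)}}\le\norm{T_{X,\beta}}$. The frequencies with $\alpha=0$ therefore contribute at most $q^{-(d+1)}\cdot q\,\mu(X)$ to $\mu(X')$.
\end{proof}

\subsubsection*{Proof of Lemma~\ref{lem:junction}: The junction expands under every character}

\begin{proof}
    Let $\Phi$ be the operator that reads the $\Sigma$-coordinate. Splitting $A$ into its parts on constant and on mean-zero functions gives $\norm{A\Phi A}\le\frac12+0.02+0.0001\le0.6$. Identify $\F_q^{32}$ with the sequences of $\log q$ pairs of edge labels. For $y\in\F_q^{32}$, let $U(y)$ be the product of $P_c\Phi P_{c'}$ over the pairs $(c,c')$ in $y$. This is the operator of a walk on $\Sigma$ with $\log q$ reads, and
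    \[
        \Big\lVert\E_yU(y)\Big\rVert\le0.6^{\log q}\le q^{-1/2}.
    \]

    Write the new coordinate as $(y_1,\dots,y_B)\in(\F_q^{32})^B$. For $i=1,\dots,B$ in turn, the walk $\Pi_r$ adds the vector $(r_i^3,r_i^5,\dots,r_i^{64B+1})$ to this coordinate and then runs $U(y_i)$. Let $U_i$ denote the operator of the latter. The digits $r_i$ are independent, so
    \[
        \E_r\omega(\langle\alpha,r\rangle)T_{\Pi_r}=S_1U_1S_2U_2\cdots S_BU_B,
    \]
    where $S_i$ is the average of the $i$-th shift weighted by $\omega(\alpha_ir_i)$.

    Each $S_i$ is diagonal in the Fourier basis of $\F_q^{32B}$. Write $S_i=S_i^0+S_i^\perp$ for its parts at the zero frequency and at the nonzero frequencies. Then $\norm{S_i^0}\le1$. At a nonzero frequency, the eigenvalue is a character sum of a polynomial of odd degree at most $64B+1$. So $\norm{S_i^\perp}\le64B/\sqrt q$ by Fact~\ref{fact:weil}.

    Expand the product into $2^B$ terms. The operator $U_i$ can change the frequency of $y_i$, but not that of any other $y_{i'}$. Suppose a term contains a factor
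    \[
        S_i^0\,U_i\,S_{i+1}^\perp\cdots S_{i'}^\perp\,U_{i'}\,S_{i'+1}^0\qquad\text{with }i'>i .
    \]
    Reading from the right, after $S_{i'}^\perp$ the frequency of $y_{i'}$ is nonzero. It is not changed again within the factor, so $S_i^0$ annihilates it, and the term vanishes.

    Thus the indices at which a surviving term uses $S^0$ form an interval, possibly empty. There are at most $(B+1)^2$ such terms. Between two adjacent indices of the interval, $U_i$ acts as $\E_yU(y)$ and contributes a factor $q^{-1/2}$. So each term has norm at most $\sqrt q\,(64B/\sqrt q)^B$.
\end{proof}

Theorem~\ref{thm:upper} also nearly matches Theorem~\ref{thm:walks}. To see this, apply it to the alphabet of pairs of edge labels of the graph in Fact~\ref{fact:expanders}, with $f(c,c')=DP_cDP_{c'}$. The mean of $f$ has norm at most $\frac12$ whenever $D$ is a contraction with $|\langle\one,D\one\rangle|\le\frac14$.

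We leave open whether the right exponent of $\log\log\frac1\eps$ is $2$ or $3$, and whether the assumption on the length of the words can be removed. For codes, Theorem~\ref{thm:walks} shows where a new idea is needed. To reach the GV bound with short walks on locally tree-like graphs, or even to come within a polylogarithmic factor of it, one must use more about $\mathrm{diag}(x)$ than its norm and its bias.

\end{document}
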